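\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}
\numberwithin{equation}{section}
\title{Exotic symplectic copies of algebraic plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct irreducible algebraic plane curves with only nodes and cusps,
each of which is topologically isotopic to infinitely many symplectic curves
that are smoothly isotopic neither to each other nor to any algebraic curve.
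The smallest example has degree $22$. We also show that irreducible symplectic
cuspidal curves of given degree, whose complements have a given finite
fundamental group, form only finitely many topological isotopy classes.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in four-dimensional symplectic topology is to understand what
can prevent a symplectic curve in $\CP^2$ from being isotopic to an algebraic
one. Because of their role as branch curves \cite{AK}, the curves of most
interest are the {\it cuspidal} ones, whose singularities are modelled on
complex nodes and ordinary cusps. In particular, all nodes in this paper are
positive.

In the absence of cusps the problem is now settled. Siebert and Tian \cite{ST}
showed that smooth symplectic curves of degree at most $17$ are isotopic to
algebraic curves. Recent preprints of Gu (see \cite[\S 1.1]{LLS}) and of Li, Li
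and Sun \cite{LLS} prove the same in every degree, for smooth and for nodal
curves respectively.

With cusps the situation changes. Moishezon \cite{Mo} found infinite families
of cuspidal curves which have the same degree and singularities but are
pairwise non-isotopic. Auroux, Donaldson and Katzarkov \cite{ADK} showed that
these families arise by braiding along an annulus, as in the work of
Fintushel--Stern \cite{FS} and Smith \cite{Sm}, and that braiding amounts to
Luttinger surgery on a branched cover. Moishezon tells his curves apart by the
fundamental groups of their complements, and \cite{ADK} uses homology classes
in the branched covers. Both are invariants of the {\it homeomorphism} type of
the pair formed by $\CP^2$ and the curve. Likewise, for the non-algebraic curve
of Orevkov described in \cite[\S 8]{GSt}, no algebraic curve has the same
singularities. These examples leave open the possibility that the obstruction
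to algebraicity is always topological.

Surfaces in $\CP^2$ that are topologically but not smoothly equivalent to
nonsingular algebraic curves do exist, by work of Finashin, Kim and Ruberman
\cite{Fi,Kim,KR}, but the isotopy theorem prevents them from being symplectic.
In the $4$-ball, exotic pairs of complex curves were found by Hayden
\cite{Ha}. Our main result shows that the exotic phenomenon occurs among closed
symplectic plane curves, and even in the topological isotopy class of an
algebraic curve. We call two curves {\it topologically isotopic} if an isotopy
of $\CP^2$ through homeomorphisms takes one to the other.

\begin{theorem}\label{main}
For every $n\ge 5$ there exist an irreducible algebraic curve
$D\subset\CP^2$ of degree $6n-8$, with $9(3n-7)$ cusps, $6(n-3)(3n-8)$ nodes
and no other singularities, and an infinite sequence of symplectic cuspidal
curves $\Sigma_1,\Sigma_2,\dots\subset\CP^2$, such that:
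\begin{enumerate}
\item every $\Sigma_j$ is topologically isotopic to $D$;
\item for $i\neq j$, no diffeomorphism of $\CP^2$ maps $\Sigma_i$ to
$\Sigma_j$;
\item no diffeomorphism of $\CP^2$ maps any $\Sigma_j$ to an algebraic curve.
\end{enumerate}
\end{theorem}

For $n=5$ the curves have degree $22$, with $72$ cusps and $84$ nodes. The
theorem implies that no topological invariant can decide whether a symplectic
plane curve is smoothly isotopic to an algebraic curve. This applies to the
fundamental group of the complement, to Alexander modules, and to the
homeomorphism types of branched covers. To our knowledge, no two closed
symplectic curves in $\CP^2$ were previously known to be topologically but not
smoothly isotopic.

The complements of these curves have finite fundamental group. Under this
assumption the topological and smooth classifications differ sharply:

\begin{theorem}\label{finite}
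Let $d\ge 1$ and let $\Gamma$ be a finite group. The irreducible symplectic
cuspidal curves $\Sigma\subset\CP^2$ of degree $d$ with
$\pi_1(\CP^2-\Sigma)\simeq\Gamma$ form finitely many topological isotopy
classes.
\end{theorem}

The curves $\Sigma_j$ are obtained from $D$ by the braiding construction of
\cite{ADK}, and two new ingredients are needed. The first is a periodicity
statement: if the complement of the curve and of the annulus has finite
fundamental group, then a suitable number of twists has no topological effect.
It follows from a version for manifolds with boundary of the finiteness theorem
of Hambleton and Kreck \cite{HK}. The second is the choice of $D$. Its
complement must have finite fundamental group, and yet it must be the branch
curve of a covering whose Seiberg--Witten invariants are sensitive to braiding.

The topological results, including Theorem \ref{finite}, are proved in \S 2.
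The algebraic curves are introduced in \S 3, and their exotic copies are
constructed and distinguished in \S 4.

\section{Topological periodicity of the braiding construction}

\subsection{A finiteness theorem}
When we write $\partial W=Y$, an orientation-preserving diffeomorphism between
$\partial W$ and $Y$ is understood to be given.

\begin{theorem}\label{rel}
Let $Y$ be a closed connected oriented $3$-manifold, $\Gamma$ a finite group
and $e$ an integer. Up to homeomorphisms that are the identity on $Y$, there
are only finitely many compact connected oriented smooth $4$-manifolds $W$ with
$\partial W=Y$, fundamental group $\Gamma$ and Euler number $e$.
\end{theorem}

The corresponding statement for closed manifolds is due to Hambleton and Kreck
\cite{HK}, and we follow their method of comparing fundamental classes in the
Postnikov $2$-type. For homotopy classification results with boundary, over
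particular classes of groups, see Conway and Kasprowski \cite{CK}. We use the
following known facts about a finite group $\Gamma$.
\begin{enumerate}
\item[(a)] There are finitely many integral lattices $L$ of given rank and
given non-zero determinant. For each of them there are finitely many conjugacy
classes of homomorphisms $\Gamma\to O(L)$, since an arithmetic group has
finitely many conjugacy classes of finite subgroups \cite[Ch.\ 4]{PR}.
\item[(b)] The Whitehead group $\mathrm{Wh}(\Gamma)$ is finitely generated, and
its standard involution is trivial modulo torsion \cite{W1}. A homotopy
equivalence of compact oriented $4$-manifolds that is a homeomorphism on the
boundary has torsion $\tau$ satisfying $\bar\tau=-\tau$, by duality (see e.g.\
\cite{JK}). Hence $\tau$ lies in the finite torsion subgroup of
$\mathrm{Wh}(\Gamma)$.
\item[(c)] The topological $s$-cobordism theorem and surgery exact sequence
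hold, relative to the boundary, for $4$-manifolds with fundamental group
$\Gamma$ \cite[7.1A and 11.3A]{FQ}. The group $L_5^s(\Z\Gamma)$ is finite
\cite{W2}.
\end{enumerate}

\proof[Proof of Theorem \ref{rel}]
Let $W_0,W_1,\dots$ be an infinite sequence of such manifolds. We must show
that two of them are homeomorphic relative to $Y$, so we may pass to
subsequences freely.

Remove from each $W_i$ neighborhoods of $|\Gamma|$ disjoint proper arcs, with
end points in a fixed ball of $Y$, that represent all the elements of $\Gamma$.
This preserves the fundamental group and adds $|\Gamma|$ summands
$S^1\times S^2$ to $Y$. A homeomorphism relative to the new boundary extends
over the removed pieces. We can therefore assume that
$\pi_1(Y)\to\pi_1(W_i)=\Gamma$ is surjective. Since $\pi_1(Y)$ is finitely
generated, we can also assume that this surjection does not depend on $i$. The
universal covers $\tilde W_i$ then have a common connected boundary $\tilde Y$.
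\smallskip

{\it Step 1: the $2$-types.} Let $\Pi_i=\pi_2(W_i)=H_2(\tilde W_i)$. By
duality, $H_3(\tilde W_i)$ and $H^3(\tilde W_i)$ vanish, so $\Pi_i$ is free
abelian of rank $|\Gamma|e-1$. The intersection form fits into an exact
sequence
$$0\longrightarrow H_2(\tilde Y)\longrightarrow \Pi_i\longrightarrow\Pi_i^*
\longrightarrow H_1(\tilde Y)\longrightarrow 0.$$
Its radical is thus $R=H_2(\tilde Y)$, and the determinant of the lattice
$\Pi_i/R$ is, up to sign, the order of the torsion of $H_1(\tilde Y)$. By (a)
we can identify all the $\Pi_i/R$, equivariantly and isometrically, with a
single lattice $L$. The group
$\mathrm{Ext}^1_{\Z\Gamma}(L,R)=H^1(\Gamma;\Hom(L,R))$ is finite. So we can
identify all the $\Pi_i$ with a single module $\Pi$, compatibly with the
inclusions of $R$ and with the intersection forms, which we denote by
$\lambda$.

The $k$-invariants lie in the finite group $H^3(\Gamma;\Pi)$, so we can assume
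that they agree too. We obtain a space $\K$, whose only non-zero homotopy
groups are $\pi_1=\Gamma$ and $\pi_2=\Pi$, and maps $f_i:W_i\to\K$ inducing the
chosen identifications.
\smallskip

{\it Step 2: the boundary values.} The restrictions $f_{i|Y}$ lift the same map
$Y\to K(\Gamma,1)$, so the difference between two of them is measured by an
element of $H^2(Y;\Pi)$. They all induce the inclusion $R\to\Pi$ on the second
homology of the covers. The differences therefore lie in the kernel of
$H^2(Y;\Pi)\to\Hom_\Gamma(R,\Pi)$. This map is rationally an isomorphism,
because $\Gamma$ is finite, so its kernel is finite. After passing to a
subsequence and performing homotopies, all the $f_i$ restrict to the same map
$g:Y\to\K$.
\smallskip

{\it Step 3: the fundamental classes.} The maps $f_i$ and $f_0$ define a map
from the closed manifold $Z_i=W_i\cup_Y(-W_0)$ to $\K$. Let $z_i\in H_4(\K)$ be
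the image of its fundamental class. The universal cover of $\K$ is a
$K(\Pi,2)$, so $H_4(\K)$ is finitely generated, and the transfer identifies
$H_4(\K;\Q)$ with $(\mathrm{Sym}^2\Pi_\Q)^\Gamma$. Under this identification,
$z_i$ is the quadratic form $u\mapsto\langle u\cup u,[\tilde Z_i]\rangle$ on
$\Pi_\Q^*$.

Suppose that $u\in\Pi_\Q^*$ vanishes on $R$, so that $u=\lambda(x,\cdot)$ for
some $x\in\Pi_\Q$. The pull-back of $u$ to $\tilde Z_i$ vanishes on $\tilde Y$.
It is therefore a sum of two classes, supported in $\tilde W_i$ and in
$\tilde W_0$, each of which is Poincar\'e dual to an element of $x+R_\Q$ for
the orientation of that piece. Its square is $\lambda(x,x)-\lambda(x,x)=0$.
Hence $z_i$ belongs to the subgroup $J\subset H_4(\K)$ of classes whose
rational image lies in $(R_\Q\cdot\Pi_\Q)^\Gamma$.

We are free to modify $f_i$ on a collar of $Y$ by a homotopy from $g$ to
itself. Any $w\in H^1(Y;\Pi)$ determines such a homotopy: change the map
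$Y\times S^1\to Y\to\K$, relative to $Y\times\{pt\}$, by the difference class
$w\times\theta$, where $\theta$ generates $H^1(S^1)$. The new map pulls $u$
back to $g^*u+u(w)\times\theta$ on $\tilde Y\times S^1$. So the modification
adds to $z_i$ a class whose quadratic form is
\begin{equation}\label{collar}
u\longmapsto \pm2\,\langle g^*u\cup u(w),[\tilde Y]\rangle .
\end{equation}
By Poincar\'e duality on $\tilde Y$ we have
$H^1(Y;\Pi)\otimes\Q=(R_\Q\otimes\Pi_\Q)^\Gamma$. Up to a non-zero factor,
\eqref{collar} is the image of $w$ under the multiplication map
$(R_\Q\otimes\Pi_\Q)^\Gamma\to(R_\Q\cdot\Pi_\Q)^\Gamma$, which is onto. The
forms \eqref{collar} therefore make up a subgroup of finite index in
$J/\mathrm{torsion}$.

Consequently we can modify the $f_i$ for $i\ge1$ so that the $z_i$ take only
finitely many values, and then assume that they are all equal. The image of
$[W_i\cup_Y(-W_1)]$ in $H_4(\K)$ is now $z_i-z_1=0$.
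\smallskip

{\it Step 4: homotopy equivalences.} Regard $f_1$ as an inclusion. The pair
$(\K,W_1)$ is $3$-connected. The only obstruction to deforming $f_i$ into $W_1$
relative to $Y$ thus lies in
$$H^4(W_i,Y;\pi_4(\K,W_1))\simeq H_0(W_i;\pi_4(\K,W_1))\simeq H_4(\K,W_1),$$
where we use duality and the relative Hurewicz theorem. Under these
isomorphisms the obstruction is $f_{i*}[W_i,Y]$. This is the image of
$z_i-z_1$, so it vanishes. We obtain maps $h_i:W_i\to W_1$ which are the
identity on $Y$ and induce isomorphisms on $\pi_1$ and $\pi_2$. The universal
covers have no homology above degree $2$, so the $h_i$ are homotopy
equivalences.
\smallskip

{\it Step 5: surgery.} By (b) we can assume that the $h_i$ with $i\ge2$ have
the same Whitehead torsion. The maps $h_2^{-1}h_i$ then define elements of the
simple structure set of $W_2$ relative to $Y$. The group of normal invariants
is
$$[W_2/Y,\,G/TOP]\simeq\Z\oplus H^2(W_2,Y;\Z/2).$$
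The first component measures the difference of signatures, so it vanishes for a
homotopy equivalence. By (c) the structure set is therefore finite, and two of
the $W_i$ are homeomorphic relative to $Y$.
\endproof

\begin{corollary}\label{power}
Let $U$ be a compact connected oriented smooth $4$-manifold with finite
fundamental group and non-empty connected boundary. Every
orientation-preserving diffeomorphism $\phi$ of $\partial U$ has a positive
power that extends to a homeomorphism of $U$.
\end{corollary}

\proof
Apply Theorem \ref{rel} to the copies of $U$ whose boundaries are parametrized
by the maps $\phi^j$, $j\ge0$.
\endproof

Recall that a homeomorphism of $\CP^2$ acting trivially on $H_2$ is isotopic to
the identity \cite{Qu,GGHKP}.

\proof[Proof of Theorem \ref{finite}]
By the adjunction formula there are finitely many possibilities for the genus
and for the numbers of nodes and cusps. Together with $d$, these data determine
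the oriented pair formed by the curve and a regular neighborhood of it. They
also determine the Euler number of the exterior. By Theorem \ref{rel} the
curves fall into finitely many classes under homeomorphisms of $\CP^2$ that
respect their orientations. Such homeomorphisms act trivially on $H_2$.
\endproof

\subsection{Braiding along an annulus}
Let $\Sigma\subset\CP^2$ be an irreducible symplectic cuspidal curve. Set
$V=S^1\times[-1,1]$, and call $s$ the second coordinate. A {\it box} for
$\Sigma$ is an embedded copy $N$ of $V\times\{|\zeta|\le2\}\subset V\times\C$
such that $\Sigma$ is transverse to $\partial N$ and
$\Sigma\cap N=V\times\{\pm1\}$. Fix a smooth function $\chi:[-1,1]\to[0,1]$
equal to $0$ for $s\le-\frac13$ and to $1$ for $s\ge\frac13$. Let $\Psi:N\to N$
be the diffeomorphism that multiplies $\zeta$ by $e^{2\pi i\chi(s)}$.

\begin{definition}
$\Sigma(N,k)$ is the curve obtained from $\Sigma$ by replacing $\Sigma\cap N$
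with $\Psi^k(\Sigma\cap N)$.
\end{definition}

In the terms of \cite[\S3]{ADK}, this is the result of $2k$ half-twists along
the annulus $\{s=0,\ \zeta\in[-1,1]\}$. Let $\nu$ be a thin closed regular
neighborhood of $\Sigma$ that meets $N$ in the product of $V$ with two small
discs. We write $U(\Sigma,N)$ for the closure of $\CP^2-(\nu\cup N)$, with its
corners smoothed.

\begin{proposition}\label{periodic}
If $\pi_1(U(\Sigma,N))$ is finite, then there is an integer $m\ge1$ such that
$\Sigma(N,k)$ is topologically isotopic to $\Sigma$ for all $k\in m\Z$.
\end{proposition}

\proof
Both $U=U(\Sigma,N)$ and $\nu\cup N$ are connected, and $H_1(\CP^2)=0$, so
$\partial U$ is connected. Let $\phi$ be the diffeomorphism of $\partial U$
equal to $\Psi$ on $V\times\{|\zeta|=2\}$ and to the identity elsewhere. By
Corollary \ref{power} there is $m\ge1$ such that $\phi^k$ extends to a
homeomorphism of $U$ for all $k\in m\Z$. Glue this extension to $\Psi^k$ on $N$
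and to the identity on $\nu-N$. The result is a homeomorphism of $\CP^2$ taking
$\Sigma$ to $\Sigma(N,k)$. These two oriented curves are homologous, so the
homeomorphism acts trivially on $H_2$.
\endproof

\section{A family of algebraic cuspidal curves}

\subsection{The curves and their branched covers}
Fix $n\ge5$ and set $d=6n-8$. We consider polynomials
\begin{equation}\label{P}
P(y,t)=\sum_{j=0}^n a_j(y)\,t^j,\qquad a_0=\ell^2g,\quad a_1=\ell q,
\end{equation}
where $\ell$ and $g$ are linear forms, $q$ is a quadratic form, and
$a_2,\dots,a_n$ are cubic forms in $y\in\C^3$. These are the equations of the
surfaces of bidegree $(3,n)$ in $\CP^2\times\CP^1$ that are double along the
line $\{\ell=t=0\}$.

Let $M$ be the blow-up of $\CP^2\times\CP^1$ along this line. Denote by $E$ the
exceptional divisor, and by $H$ and $F$ the pull-backs of the hyperplane
classes of the two factors. The proper transform $X$ of $\{P=0\}$ has class
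$$3H+nF-2E=H+(n-2)F+2(H+F-E).$$
The systems $|H|$, $|F|$ and $|H+F-E|$ have no base points and together embed
$M$, so this class is very ample. For general $P$ the surface $X$ is therefore
smooth and simply connected.

The proper transform of $\CP^2\times\{0\}$ has class $F-E$ and normal bundle
$\mathcal O(-1)$. It meets $X$ along the line $S=\{g=0\}$, so $S$ is a
$(-1)$-curve in $X$. Since $K_M=-3H-2F+E$, adjunction gives
\begin{equation}\label{KX}
K_X=(n-3)F+S.
\end{equation}
Hence $K_X^2=-1$ and $p_g=n-2$, and Noether's formula gives the Euler number
$e(X)=12n-11$. All of this holds for $n=3$ as well. In that case \eqref{KX}
shows that $X$ is an elliptic K3 surface blown up at one point of the fiber
over $t=0$.

Let $f:X\to\CP^2$ be the projection. The discriminant of a binary form lies in
the ideal generated by $a_0$ and $a_1^2$. Therefore
$$\Delta=\Disc_t(P)/\ell^2$$
is a polynomial on the space $Z=\C^{n+2}$ with coordinates
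$(\ell,g,q,a_2,\dots,a_n)$. It has degree $d$ for the weights
$(1,1,2,3,\dots,3)$. A choice of $P$ is the same as a weighted homogeneous map
$\Phi:\C^3\to Z$, and we define
$$D=\{\Delta\circ\Phi=0\}\subset\CP^2.$$

\begin{lemma}\label{generic}
For general $P$, the curve $D$ is reduced and cuspidal of degree $d$, and $f$
is a finite map of degree $n$ with branch curve $D$. The monodromy of a
meridian is a transposition. The two local meridians give disjoint
transpositions at a node and generate a copy of $S_3$ at a cusp.
\end{lemma}

\proof
The open set $\{\ell\ne0\}\subset Z$ is the product of $\C^*$ with the space of
binary forms of degree $n$. Outside a subset of codimension $3$, a form with a
multiple root has one double root, two double roots or one triple root. The
discriminant is then respectively smooth, transversally nodal or transversally
cuspidal, with the stated monodromy.

On the hyperplane $\{\ell=0\}$ we have
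$$\Delta=(q^2-4ga_2)\,a_2^2\,\Disc(a_2+a_3t+\dots+a_nt^{n-2}).$$
The first and third factors are simple, so $d\Delta\ne0$ at their general
zeros. Next set $a_2=0$, take the other coordinates general, and let
$\ell\to0$. Three roots of $P$ tend to zero, and their differences all have
order $|\ell|^{1/2}$. So $\Disc(P)$ vanishes to order exactly $3$ in $\ell$,
and $\partial\Delta/\partial\ell\ne0$. It follows that the singular points of
$\{\Delta=0\}$ lying on $\{\ell=0\}$ have codimension at least $3$ in $Z$.

Over a point where $\ell=0$, the fiber of $M\to\CP^2$ has two components. The
equation of $X$ restricts to them as $g+qu+a_2u^2$, where $u=t/\ell$, and as
$a_2+\dots+a_nt^{n-2}$. It has $n$ distinct zeros when $\Delta\neq0$. The
locus where it vanishes identically on a component has codimension at least $4$
in $Z$.

The evaluation map $(\Phi,y)\mapsto\Phi(y)$ is a submersion for $y\neq0$. A
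general $\Phi$ is therefore transverse to all the strata above. Since they are
$\C^*$-invariant, $\Phi(\C^3-0)$ misses those of codimension at least $3$. The
lemma follows.
\endproof

\subsection{The fundamental group of the complement}

\begin{proposition}\label{group}
For general $P$, the curve $D$ is irreducible, and
$$\pi_1(\CP^2-D)\simeq\{(\sigma,j)\in S_n\times\Z/d\ :\
\mathrm{sign}(\sigma)=(-1)^j\}.$$
In particular this group is finite. Up to conjugation, it has only one
surjection onto $S_n$ that sends meridians to transpositions.
\end{proposition}

\proof
We first compute in $Z$. Let $\mathcal B$ be the space of binary forms of
degree $n$ with distinct roots. Its open subset $\{a_n\ne0\}$ has fundamental
group $\Z\times B_n$, where $B_n$ is the braid group, with standard generators
$\sigma_i$. Filling in $\{a_n=0\}$ expresses the generator of $\Z$ in terms of
braids. So $\pi_1(\mathcal B)$ is a quotient of $B_n$.

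The group $G=\pi_1(Z-\{\Delta=0\})$ is a quotient of
$$\pi_1(Z-\{\ell\Delta=0\})=\pi_1(\C^*\times\mathcal B)
=\langle\gamma\rangle\times\pi_1(\mathcal B).$$
Consider a small meridian of $\{\ell=0\}$ at a general point. Its image in
$\mathcal B$ stays near a form with a single double root. Since
$\Disc(P)=\ell^2\Delta$, it winds twice around the discriminant. This meridian
is therefore conjugate to $\gamma\sigma_1^2$, and $\sigma_1^2=\gamma^{-1}$ in
$G$. Thus $G$ is a quotient of the group $G_0$ obtained from $B_n$ by making
$\sigma_1^2$ central.

In $G_0$ all the $\sigma_i^2$ are equal, and they generate the kernel of
$G_0\to S_n$. The permutation and the exponent sum therefore identify $G_0$
with
$$\{(\sigma,j)\in S_n\times\Z\ :\ \mathrm{sign}(\sigma)=(-1)^j\}.$$

To pass from $Z$ to $\CP^2$ we need a weighted form of Zariski's hyperplane
section theorem (compare \cite{Sh}), which we deduce from the usual one. Let
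$r=10(n+2)$. Define $\hat\Phi:\C^r\to Z$ by writing each coordinate of weight
$w$ as the sum of the $w$-th powers of ten variables, using different variables
for different coordinates. The general fiber of $\hat\Phi$ is a product of
smooth affine Fermat hypersurfaces of dimension $9$, so it is connected and
simply connected. Every fiber contains a point at which $\hat\Phi$ is a
submersion. By \cite[Lemma 1.5]{No}, these two properties imply that
$$\pi_1(\C^r-\{\Delta\circ\hat\Phi=0\})\simeq G.$$
As $G$ has cyclic abelianization, the hypersurface
$\{\Delta\circ\hat\Phi=0\}$ is irreducible.

Every ternary form of degree $w\le3$ is a sum of ten $w$-th powers of linear
forms. So a general $\Phi$ is the restriction of $\hat\Phi$ to a general linear
subspace $\C^3\subset\C^r$. By the theorems of Bertini and Zariski, $D$ is
irreducible and $\pi_1(\CP^2-D)$ is a quotient of $G$, hence of $G_0$. The map
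$G_0\to S_n$ factors through this quotient, and $H_1(\CP^2-D)=\Z/d$. So the
kernel is $\{1\}\times d\Z$, as claimed.

Finally, $S_n$ has trivial center. Any surjection $\pi_1(\CP^2-D)\to S_n$
therefore kills $\sigma_1^2$ and induces an automorphism of $S_n$. An
automorphism that preserves transpositions is inner.
\endproof

We can now count the singular points. The ramification curve of $f$ is the
normalization of $D$, and its class is $K_X+3H$. We have $H^2=n$, and
$K_X\cdot H=3n-8$ by \eqref{KX}. So its genus $g_D$ satisfies
$$2g_D-2=(K_X+3H)\cdot(2K_X+3H)=36n-74.$$
If $\kappa$ is the number of cusps, additivity of the Euler number gives
$e(X)=3n+(2g_D-2)-\kappa$. Hence $\kappa=9(3n-7)$, and the number of nodes is
$$\tfrac12(d-1)(d-2)-g_D-\kappa=6(n-3)(3n-8).$$

\section{Exotic symplectic plane curves}

\subsection{A degeneration of $D$}
To find a box, we let two sheets of $D$ converge to the cubic $C=\{a_3=0\}$.
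Write
$$P_-=a_0+a_1t+a_2t^2+a_3t^3,\qquad P_+=a_3+a_4t+\dots+a_nt^{n-3}.$$
Let $\Delta_\pm$ be the discriminants of these two binary forms, and set
$\Theta=a_2a_4\Delta_-\Delta_+$.

Start from coefficients for which $C$ is an irreducible nodal cubic and
$\Theta$ does not vanish at the node. Choose a Milnor ball $\mathbb B$ around
the node on which $\Theta\ne0$, and an affine chart containing it. Now perturb
the coefficients slightly so that they become general. Then $C$ is smooth, and
$C\cap\mathbb B$ is an annulus whose core $\beta$ does not separate $C$.
Moreover, the winding number of $a_3$ gives an isomorphism
$\pi_1(\mathbb B-C)\simeq\Z$.

Choose a simple loop $\alpha\subset C$ in the affine chart that avoids the
finite set $C\cap\{\Theta=0\}$, meets $\mathbb B$ in one arc, and crosses
$\beta$ once. After pushing $\alpha$ across a simple zero of $a_2a_4$ if
necessary, we can assume that $a_2a_4$ has even winding number along $\alpha$.
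Let $\Omega$ be the union of $\mathbb B$ with a thin compact neighborhood of
$\alpha$. On $\Omega$ the function $\Theta$ has no zeros, and $a_2a_4$ has a
single-valued square root.

For $\delta>0$, let $P_\delta$ be obtained from $P$ by multiplying $a_j$ by
$\delta^{2(j-3)}$ for each $j>3$. The polynomial $P_1=P$ is general in the
sense of \S3, so the same is true of $P_\delta$ for all but finitely many
$\delta$. From now on, $X$, $f$ and $D$ are those associated with $P_\delta$,
for a sufficiently small $\delta$. In the coordinate $\tau=\delta t$, the
equation of $X$ reads
\begin{equation}\label{neck}
a_3=\delta\,\psi,\qquad
\psi(y,\tau)=-\sum_{j\neq3}\delta^{|j-3|-1}a_j\tau^{j-3}
=-(a_2\tau^{-1}+a_4\tau)+O(\delta).
\end{equation}
For $y\in\Omega$, the function $\psi(y,\cdot)$ has two non-degenerate critical
points near $\pm\sqrt{a_2/a_4}$. We write its critical values there as
$u_0\pm u_1$. The functions $u_0=O(\delta)$ and
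$u_1=2\sqrt{a_2a_4}+O(\delta)$ are holomorphic on $\Omega$. Set
$$\zeta=(\delta^{-1}a_3-u_0)/u_1.$$

\begin{lemma}\label{sheets}
For small $\delta$ we have $D\cap\Omega=\{\zeta=\pm1\}$.
\end{lemma}

\proof
For general values of the $a_j$, three roots of $P_\delta$ tend to those of
$P_-$ as $\delta\to0$. The others, multiplied by $\delta^2$, tend to those of
$P_+$. Substituting this in the product formula for the discriminant gives the
polynomial identity
$$\Disc(P_\delta)=\delta^{2(n-3)(n-4)}
\bigl(a_3^2\,\Delta_-\Delta_++O(\delta^2)\bigr).$$
Thus $a_3=O(\delta)$ on $D\cap\Omega$. The same bound clearly holds on
$\{\zeta=\pm1\}$.

At a point of $\Omega$ where $a_3=O(\delta)$, the roots of $P_\delta$ form
three groups. Two are close to the roots of $a_0+a_1t+a_2t^2$. Another $n-4$,
after multiplication by $\delta^2$, are close in $\CP^1$ to the roots of
$a_4+\dots+a_nt^{n-4}$. All of these are simple because $\Theta\ne0$. The last
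two are the solutions of \eqref{neck} with $\tau$ in a fixed compact annulus.
They coincide exactly when $\delta^{-1}a_3=u_0\pm u_1$.
\endproof

\subsection{The curves $D_k$}
Let $\pr$ be the projection onto $C$ of a fixed tubular neighborhood. Let
$V=S^1\times[-1,1]\subset C$ be a thin neighborhood of $\alpha$ that meets
$\beta$ in $\{pt\}\times[-1,1]$. Let $V'$ be a compact neighborhood of
$V\cup\beta$ in $C$, lying in the interior of $\Omega$. The function
$\delta u_1\zeta$ converges smoothly to $a_3$ as $\delta\to0$. So $(\pr,\zeta)$
are coordinates on a tube over $V'$ whose size does not depend on $\delta$. By
Lemma \ref{sheets},
$$N=\{\pr\in V,\ |\zeta|\le2\}$$
is a box for $D$.

For $k\ge0$, choose a smooth function $\rho_k:[-1,1]\to(0,1]$ with
$|\rho_k'|\le3$, equal to $1$ near $\pm1$ and to $1/(k+1)$ on
$[-\frac13,\frac13]$. Let $D_k$ be the curve obtained from $D$ by replacing
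$D\cap N$ with the two graphs
$$\zeta=\pm\rho_k(s)\,e^{2\pi ik\chi(s)}.$$
It differs from $D(N,k)$ by a smooth isotopy supported in the interior of $N$.

The functions defining these graphs are bounded in $C^1$ independently of $k$.
In the fixed metric of $\CP^2$, the graphs are therefore within $C^1$-distance
$O(\delta)$ of the complex curve $C$, uniformly in $k$. Hence, for a single
small value of $\delta$, all the $D_k$ are symplectic for the Fubini--Study
form. They coincide with $D$ near its singular points.

\begin{lemma}\label{U}
The inclusion induces an isomorphism $\pi_1(U(D,N))\simeq\pi_1(\CP^2-D)$.
\end{lemma}

\proof
Let $Q$ be the disc $\{|\zeta|\le2\}$ with two small discs around $\pm1$
removed. The exterior of $D$ is obtained from $U=U(D,N)$ by attaching
$V\times Q$ along $\partial V\times Q$ and $V\times\{|\zeta|=2\}$. Now $Q$
deformation retracts onto the union of its outer circle with the segment
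$I=[-2i,2i]$. Up to homotopy, we are therefore attaching $V\times I$ along its
boundary. This amounts to attaching the $2$-cell $(\beta\cap V)\times I$ and
one $3$-cell. It suffices to show that the boundary of this $2$-cell is
null-homotopic in $U$.

The rest of the annulus $\beta\times I$ is a rectangle contained in $U$. So it
is enough to contract the two loops $\beta\times\{\pm2i\}$ in $U$. Along these
loops $a_3=\delta(u_0\pm2iu_1)$. This has winding number zero, since $u_0$ is
small and $u_1$ is bounded away from zero on the ball $\mathbb B$. Push the
loops away from $C$ by increasing $|\zeta|$, until they reach a fixed small
distance from $C$. As $\delta\to0$, the resulting loops converge to fixed loops
in $\mathbb B-C$ along which $a_3$ has winding number zero. These limits bound
singular discs in $\mathbb B-C$. For small $\delta$ the discs miss
$\{|\zeta|\le2\}$, so by Lemma \ref{sheets} they lie in $U$.
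\endproof

\subsection{The manifolds $X_k$}
We first describe $X$ as a fiber sum. Fix a large constant $c$. As
$\delta\to0$, the part of $X$ over $\{|t|\le c\}$ converges to the
corresponding part of the surface associated with $P_-$. That surface is the
case $n=3$ of \S3.1, so it is an elliptic K3 surface blown up once. In the
coordinate $\delta^2t$, the part of $X$ over $\{|\delta^2t|\ge1/c\}$ converges
to the corresponding part of $\{P_+=0\}$. This is a smooth surface of bidegree
$(3,n-3)$ in $\CP^2\times\CP^1$, namely the elliptic surface $E(n-3)$. Over the
annulus $A$ between these two regions all the fibers are close to $C$, and
$(\pr,t)$ identifies this part of $X$ with $C\times A$.

Write $E(p)^\circ$ for the complement in $E(p)$ of a tubular neighborhood of a
smooth fiber; it is simply connected (see \cite{GS} for the standard facts on
elliptic surfaces). We have obtained a decomposition
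$$X=X_-\cup_{C\times S^1}X_+,\qquad
X_-=E(2)^\circ\,\#\,\overline{\CP}{}^2,\quad X_+=E(n-3)^\circ .$$

By the proof of Lemma \ref{sheets}, $f^{-1}(N)$ consists of $n-2$ copies of $N$
and of a double cover $\tilde N$ of $N$. The latter lies in $C\times A$. Its
fiber over a point of $V$ is the double cover of $\{|\zeta|\le2\}$ branched at
$\pm1$, and by \eqref{neck} this is an essential subannulus of $A$. Replace
$\tilde N$ with the double cover of $N$ branched along $D_k\cap N$ that agrees
with it near $\partial N$. This gives an $n$-fold cover $X_k\to\CP^2$, simply
branched along $D_k$. Its monodromy group is still $S_n$, since by Lemma
\ref{U} this is already so over $U(D,N)$.

A half-twist of the two branch points lifts to a Dehn twist of the annulus. As
in \cite[Proposition 3.1]{ADK}, passing from $X$ to $X_k$ therefore replaces
$C\times A$ with the $A$-bundle over $C$, trivialized along its boundary, whose
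monodromy across $V$ is the $2k$-th power of the Dehn twist of $A$. A Dehn
twist of $A$ is undone by rotating one boundary circle through a full turn.
Hence
\begin{equation}\label{glue}
X_k=X_-\cup_{\phi_k}X_+,\qquad \phi_k(v,z)=(v,h(v)^{\pm2k}z)
\quad\text{for }(v,z)\in C\times S^1,
\end{equation}
where $h:C\to S^1$ equals $e^{2\pi i\chi(s)}$ on $V$ and $1$ elsewhere. In
particular $X_k$ is simply connected. It has the same Euler number and
signature as $X$, so $b^+(X_k)>1$.

We regard Seiberg--Witten basic classes as homology classes.

\begin{proposition}\label{SW}
Let $k\ge1$, and let $\Lambda_k\subset H_2(X_k)$ be the subgroup generated by
the differences of basic classes. Then the torsion subgroup of
$H_2(X_k)/\Lambda_k$ has order $16k$, and the radical of the intersection form
on $\Lambda_k$ has rank $2$.
\end{proposition}

\proof
Since $H_1(X_\pm)=0$, the Mayer--Vietoris map $H_2(X_k)\to H_1(C\times S^1)$ is
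onto. By duality, so is the restriction $H^2(X_k)\to H^2(C\times S^1)$.
Therefore $H_2(C\times S^1)$ injects onto a direct summand of $H_2(X_k)$.

Let $F_\pm$ be the fiber classes of $X_\pm$, and let $T=[\alpha\times S^1]$.
These classes lie in $H_2(C\times S^1)$, on which the intersection form
vanishes, and they are orthogonal to the exceptional class $S$. It follows that
$F_-$, $T$ and $S$ are part of a basis of $H_2(X_k)$. By \eqref{glue},
$$F_+=F_-\pm2kT.$$

We now use the product formula of \cite{MMS} and \cite[Theorem 1.1]{Ta}. If a
closed $4$-manifold with $b^+>1$ is split along a $3$-torus on which some real
cohomology class of degree $2$ is non-zero, then its Seiberg--Witten series is
the product of the relative series of the two pieces. Up to sign, the relative
series of $E(p)^\circ$ is $(e^F-e^{-F})^{p-1}$, where $F$ is the fiber class.
Together with the blow-up formula, this gives
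$$SW(X_k)=\pm\,(e^{F_-}-e^{-F_-})\,(e^{F_+}-e^{-F_+})^{n-4}\,(e^S+e^{-S}).$$
The classes $F_-$, $F_+$ and $S$ are linearly independent, so no terms cancel.
Since $n\ge5$, we obtain
$$\Lambda_k=\langle 2F_-,\,2F_+,\,2S\rangle=\langle 2F_-,\,4kT,\,2S\rangle.$$
Both assertions follow.
\endproof

\subsection{Proof of Theorem \ref{main}}
The degree, singularities and irreducibility of $D$ were established in \S3. By
Proposition \ref{group} and Lemma \ref{U}, the group $\pi_1(U(D,N))$ is finite.
Let $m$ be the integer given by Proposition \ref{periodic}, and set
$\Sigma_j=D_{mj}$. These curves are symplectic and satisfy (1).

Now let $k$ be a positive multiple of $m$. Suppose that a diffeomorphism of
$\CP^2$ maps $D_k$ to a curve $D'$ which is either algebraic or one of the
$\Sigma_i$. Such a diffeomorphism necessarily preserves orientation. The curve
$D'$ is cuspidal, because nodes and cusps of complex curves are characterized
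by their topological types. Transporting the monodromy of $X_k$ gives a
branched cover $X'$ with branch curve $D'$. It is a smooth manifold, because
its local monodromy is as in Lemma \ref{generic}.

We claim that $X'$ and $X_k$ have the same Seiberg--Witten invariants. Remove
the singular points of the two curves from $\CP^2$. By uniqueness of tubular
neighborhoods, we can then make the diffeomorphism linear and isometric on
small normal discs of the curves, and it lifts smoothly to the covers. So $X_k$
and $X'$ become diffeomorphic after finitely many points are removed from each.
This means that $X'$ is obtained from $X_k$ by replacing finitely many balls
with contractible manifolds bounded by $S^3$. In other words, $X'$ is the
connected sum of $X_k$ with a homotopy sphere. Such a sum does not change the
Seiberg--Witten invariants \cite{KMT}, which proves the claim.

Suppose first that $D'=D_l$, where $l$ is a positive multiple of $m$. Then $D'$
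is topologically isotopic to $D$, so the uniqueness statement in Proposition
\ref{group} gives $X'=X_l$. By Proposition \ref{SW} we have $16k=16l$. This
proves (2).

Suppose next that $D'$ is algebraic. By the Riemann existence theorem, $X'$ is
then a smooth projective surface, and it has $b^+>1$. The basic classes of its
minimal model are rational multiples of the canonical class \cite{FM}. By the
blow-up formula, the differences of basic classes of $X'$ span the orthogonal
sum of a space of dimension at most $1$ and a negative definite space. The
radical of this space has dimension at most $1$, which contradicts Proposition
\ref{SW}. This proves (3), and completes the proof of Theorem \ref{main}.

\begin{remark}\rm
The double line in \eqref{P} is what makes the argument work. For a general
surface of bidegree $(3,n)$, the proof of Proposition \ref{group} shows that
the fundamental group of the complement of the branch curve surjects onto the
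braid group of the sphere. That group is infinite for $n\ge4$, so the results
of \S2 do not apply. The double line makes $\sigma_1^2$ central, while the
covering surface keeps its elliptic fibration.
\end{remark}

\begin{remark}\rm
The integer $m$ comes from a finiteness argument, and we have not determined
it. Nor do we claim that $22$ is the smallest degree in which exotic symplectic
cuspidal curves exist. Finally, our method does not address the remaining
comparison, namely whether smoothly isotopic symplectic cuspidal curves must be
symplectically isotopic.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ADK} D. Auroux, S. K. Donaldson, L. Katzarkov, {\it Luttinger surgery
along Lagrangian tori and non-isotopy for singular symplectic plane curves},
Math. Ann. {\bf 326} (2003), 185--203.
\bibitem{AK} D. Auroux, L. Katzarkov, {\it Branched coverings of $\CP^2$ and
invariants of symplectic 4-manifolds}, Invent. Math. {\bf 142} (2000),
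631--673.
\bibitem{CK} A. Conway, D. Kasprowski, {\it 4-manifolds with a given boundary},
arXiv:2510.18836.
\bibitem{Fi} S. Finashin, {\it Knotting of algebraic curves in $\CP^2$},
Topology {\bf 41} (2002), 47--55.
\bibitem{FS} R. Fintushel, R. Stern, {\it Symplectic surfaces in a given
homology class}, J. Differential Geom. {\bf 52} (1999), 203--222.
\bibitem{FQ} M. Freedman, F. Quinn, {\it Topology of 4-manifolds}, Princeton
Univ. Press, 1990.
\bibitem{FM} R. Friedman, J. Morgan, {\it Algebraic surfaces and
Seiberg--Witten invariants}, J. Algebraic Geom. {\bf 6} (1997), 445--479.
\bibitem{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal, M. Powell,
{\it Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.
\bibitem{GSt} M. Golla, L. Starkston, {\it The symplectic isotopy problem for
rational cuspidal curves}, arXiv:1907.06787.
\bibitem{GS} R. Gompf, A. Stipsicz, {\it 4-manifolds and Kirby calculus},
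Grad. Stud. Math. {\bf 20}, Amer. Math. Soc., 1999.
\bibitem{HK} I. Hambleton, M. Kreck, {\it On the classification of topological
4-manifolds with finite fundamental group}, Math. Ann. {\bf 280} (1988),
85--104.
\bibitem{Ha} K. Hayden, {\it Exotically knotted disks and complex curves},
arXiv:2003.13681.
\bibitem{JK} B. Jahren, S. Kwasik, {\it Whitehead torsion of inertial
$h$-cobordisms}, arXiv:1711.04546.
\bibitem{Kim} H. J. Kim, {\it Modifying surfaces in 4-manifolds by twist
spinning}, Geom. Topol. {\bf 10} (2006), 27--56.
\bibitem{KR} H. J. Kim, D. Ruberman, {\it Topological triviality of smoothly
knotted surfaces in 4-manifolds}, Trans. Amer. Math. Soc. {\bf 360} (2008),
5869--5881.
\bibitem{KMT} D. Kotschick, J. Morgan, C. Taubes, {\it Four-manifolds without
symplectic structures but with nontrivial Seiberg--Witten invariants}, Math.
Res. Lett. {\bf 2} (1995), 119--124.
\bibitem{LLS} J. Li, Y. Li, H.-Y. Sun, {\it Symplectic isotopy of nodal plane
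curves and fillings of transverse links}, arXiv:2612.45384.
\bibitem{Mo} B. Moishezon, {\it The arithmetic of braids and a statement of
Chisini}, Contemp. Math. {\bf 164} (1994), 151--175.
\bibitem{MMS} J. Morgan, T. Mrowka, Z. Szab\'o, {\it Product formulas along
$T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. {\bf 4} (1997),
915--929.
\bibitem{No} M. Nori, {\it Zariski's conjecture and related problems}, Ann.
Sci. \'Ecole Norm. Sup. {\bf 16} (1983), 305--344.
\bibitem{PR} V. Platonov, A. Rapinchuk, {\it Algebraic groups and number
theory}, Academic Press, 1994.
\bibitem{Qu} F. Quinn, {\it Isotopy of 4-manifolds}, J. Differential Geom.
{\bf 24} (1986), 343--372.
\bibitem{Sh} I. Shimada, {\it Fundamental groups of complements to singular
plane curves}, Amer. J. Math. {\bf 119} (1997), 127--157.
\bibitem{ST} B. Siebert, G. Tian, {\it On the holomorphicity of genus two
Lefschetz fibrations}, Ann. of Math. {\bf 161} (2005), 959--1020.
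\bibitem{Sm} I. Smith, {\it Symplectic submanifolds from surface fibrations},
Pacific J. Math. {\bf 198} (2001), 197--205.
\bibitem{Ta} C. Taubes, {\it The Seiberg--Witten invariants and 4-manifolds
with essential tori}, Geom. Topol. {\bf 5} (2001), 441--519.
\bibitem{W1} C. T. C. Wall, {\it Norms of units in group rings}, Proc. London
Math. Soc. {\bf 29} (1974), 593--632.
\bibitem{W2} C. T. C. Wall, {\it Classification of Hermitian forms VI. Group
rings}, Ann. of Math. {\bf 103} (1976), 1--80.
\end{thebibliography}

\end{document}
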